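\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HC}{\mathbb H^2_{\mathbb C}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Tol}{\mathrm{Tol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\hyp}{g_{\mathrm{hyp}}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
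\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Almost-Fuchsian representations in every component]{Almost-Fuchsian representations in every component of the $\PU(2,1)$ character variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, in large genus, every connected component of the $\PU(2,1)$ character variety of a closed surface contains an almost-Fuchsian representation. For the Toledo invariant $2-2g+\frac23d$ with $d\leq g/6$, the equivariant minimal surface can be chosen holomorphic, with squared second fundamental form of the optimal order $d/g$. Such surfaces were known for $d$ fixed and $g$ large. We also show that every component contains a convex-cocompact representation, in every genus $g\geq2$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\Sigma_g$ be a closed oriented surface of genus $g\geq2$. By a theorem of Xia~\cite{Xia00}, the components of the character variety of $\pi_1\Sigma_g$ in $\PU(2,1)$ correspond to the values of the Toledo invariant,
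\[
\Tol(\rho)\in\tfrac23\Z\cap[2-2g,2g-2]\,.
\]
The two extreme components consist of representations preserving a complex line~\cite{Tol89}. In the other ones, discreteness can be detected on minimal surfaces. Give $\HC$ the metric with sectional curvature in $[-4,-1]$. A representation is \emph{almost-Fuchsian} if it has an equivariant minimal immersion $f$ with $\sup|\II_f|<1$, and it is then convex-cocompact.

Bronstein~\cite[Theorem A]{Bro24} proved that for fixed $d>0$ and $\eta>0$, and for $g$ large enough, some representation of Toledo invariant $2-2g+\frac23d$ has an equivariant holomorphic immersion with $\sup|\II_f|^2<\eta$. He suggested that this might extend to $d=o(\sqrt g)$. Our first result reaches $d$ proportional to $g$, with explicit constants.

\begin{theorem*}[A]
Let $g$ and $d$ be integers with $1\leq d\leq g/6$. There is an almost-Fuchsian representation $\rho:\pi_1\Sigma_g\to\PU(2,1)$ with an equivariant holomorphic immersion $f$ such that
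\[
\sup|\II_f|^2<\frac{4d}{g-2d}\leq\frac{6d}{g}\quad\text{and}\quad\Tol(\rho)=2-2g+\frac23d\,.
\]
\end{theorem*}

The order $d/g$ is optimal: any equivariant holomorphic immersion with this Toledo invariant has $\sup|\II_f|^2\geq\frac{2d}{3g-3-d}$ (Proposition~\ref{prop:lower}). Taking $d=1$ gives:

\begin{corollary}
In every genus $g\geq6$, there is an almost-Fuchsian representation whose minimal surface is holomorphic and which does not lift to $\SU(2,1)$.
\end{corollary}

The same lower bound shows that holomorphic surfaces cannot be almost-Fuchsian when $d\geq g-1$. General minimal surfaces, on the other hand, cover the whole range. Set
\[
\eta_*=\frac{443-140\sqrt7}{243}=0.2987\ldots
\]

\begin{theorem*}[B]
Let $\eta\in(\eta_*,1)$. There is $g_0$ such that, for every $g\geq g_0$ and every $\tau\in\frac23\Z\cap[2-2g,2g-2]$, there is a representation $\rho:\pi_1\Sigma_g\to\PU(2,1)$ with an equivariant minimal immersion $f$ such that
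\[
\sup|\II_f|^2<\eta\quad\text{and}\quad\Tol(\rho)=\tau\,.
\]
In particular, in large genus every component contains an almost-Fuchsian representation.
\end{theorem*}

This settles in large genus the problem, raised in~\cite[Section 3.1]{Bro24}, of finding the components which contain almost-Fuchsian representations. Some positive lower bound on $\eta$ is needed in Theorem~B:

\begin{theorem*}[C]
Let $f$ be a $\rho$-equivariant minimal immersion with $\sup|\II_f|^2\leq\eta\leq\frac1{20}$. Then either $f$ is Lagrangian and $\Tol(\rho)=0$, or $|\Tol(\rho)|\geq(1-\eta)(2g-2)$.
\end{theorem*}

Thus, for $\eta\leq\frac1{20}$, the bound $\sup|\II_f|^2\leq\eta$ can be achieved for all $d\leq\eta g/6$, and for no $d$ with $3\eta(g-1)<d<3g-3$, even by non-holomorphic minimal surfaces.

If one only asks for convex-cocompactness, no hypothesis on the genus is needed. The next result answers another question left open in~\cite{Bro24}.

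\begin{theorem*}[D]
Let $g\geq2$ and $0\leq p\leq3g-3$ be integers. There is a convex-cocompact representation $\rho:\pi_1\Sigma_g\to\PU(2,1)$ with $\Tol(\rho)=-\frac23p$, such that $\rho\backslash\HC$ is diffeomorphic to the disc bundle of Euler number $2g-2-p$ over $\Sigma_g$. In particular, every component contains a convex-cocompact representation.
\end{theorem*}

\subsection{Comparison with Bronstein's construction}
For Theorem~A we keep two ideas of~\cite{Bro23,Bro24}. The curvature equations are solved by a fixed point argument, and this requires a holomorphic section which is \emph{balanced}, meaning that its mean square is comparable to its maximum. There, the surfaces are covers with a uniform spectral gap, and the estimate for the Poisson equation loses a factor $\sqrt g$. We work instead on surfaces with an automorphism of order $2g+1$. On them, a one-sided bound on the Laplacian forces an invariant section to be balanced, and nothing is lost as $g$ grows.

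Theorem~B is proved by gluing. Its main ingredient is an explicit minimal surface, asymptotic to a complex line at one end and to a Lagrangian plane at the other. The constant $\eta_*$ is the maximum of $|\II|^2$ on this surface.

\subsection{Some context: surface groups in complex hyperbolic geometry}
\subsubsection{Convex-cocompact representations}
Goldman--Kapovich--Leeb~\cite{GKL01} found convex-cocompact representations in all the components that lift to $\SU(2,1)$, by amalgamating groups that preserve complex lines with groups that preserve Lagrangian planes. The idea of combining these two kinds of pieces in Theorem~B comes from their work. Discrete faithful representations with non-integer Toledo invariant were found in particular genera by Anan'in--Grossi--Gusevskii~\cite{AGG11} and Anan'in--Gusevskii~\cite{AG05}. Triangle groups, which we use for Theorem~A, are also the source of the examples in~\cite{AGG11}.

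It is conjectured in~\cite{AGG11} that a disc bundle over $\Sigma_g$ with Euler number $e$ has a complex hyperbolic structure exactly when $|e|\leq2g-2$. Reversing the orientation changes the sign of $e$, so Theorem~D gives the existence half of this conjecture, up to orientation.

\subsubsection{Variations of Hodge structure}
The representations of Theorem~D are holonomies of Hodge bundles described by Loftin--McIntosh~\cite{LM19}. The gradient argument that we apply to them is due to Filip~\cite{Fil21}. It was extended by Zhang~\cite{Zha25} to $\SO_0(2,3)$. With related techniques, Li--Zhang~\cite{LZ26} obtained quasi-isometric embeddings for all non-maximal Toledo invariants in $\PU(2,n+1)$, $n\geq1$. The argument gives no bound on the second fundamental form.

\subsubsection{Almost-Fuchsian representations}
The notion goes back to Uhlenbeck~\cite{Uhl83} in $\mathbb H^3$. In $\HC$, the earlier examples we know of are the Lagrangian ones of Loftin--McIntosh~\cite{LM13}, the holomorphic ones of~\cite{Bro24}, and their small deformations. Our genus $g_0$ is not explicit, and we do not determine the sharp constants. The following remains open.

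\begin{question}
Does every component contain an almost-Fuchsian representation when $g$ is small? What is the largest $d$, between $g/6$ and $g-1$, for which the minimal surface can be holomorphic? For which $\eta$ between $\frac1{20}$ and $\eta_*$ does Theorem~B hold?
\end{question}

\section{Minimal immersions in the complex hyperbolic plane}
\subsection{Conventions}
The holomorphic sectional curvature of $\HC$ is $-4$. Its K\"ahler form is $\omega$ and its Ricci form is $-6\omega$. For an immersion $f$, we denote by $H$ the trace of $\II_f$, and we put
\[
|\II_f|=\max_{|v|=1}|\II_f(v,v)|=\max_{|v|=|v'|=1}|\II_f(v,v')|\,.
\]
For any smooth $\rho$-equivariant map $f$,
\[
\Tol(\rho)=-\frac2\pi\int_{\Sigma_g}f^*\omega\,.
\]
Holomorphic immersions thus have negative Toledo invariant, as in~\cite{Bro24}. Conjugating by an antiholomorphic isometry changes the sign of $\Tol$.

Let $f$ be a minimal immersion of an oriented surface, and $(e_1,e_2)$ an oriented orthonormal frame. The K\"ahler angle $\alpha\in[0,\pi]$ is defined by $\cos\alpha=\omega(e_1,e_2)$. The Gauss equation is
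\begin{equation}\label{eq:gauss}
K=-1-3\cos^2\alpha-|\II_f(e_1,e_1)|^2-|\II_f(e_1,e_2)|^2\,.
\end{equation}
Where $0<\alpha<\pi$, we have
\begin{equation}\label{eq:angle}
|\nabla\alpha|\leq2|\II_f|\quad\text{and}\quad\Delta\log\tan\frac\alpha2=-6\cos\alpha\,.
\end{equation}
The inequality follows by differentiating $\omega(e_1,e_2)$, since the normal part of $Je_i$ has length $\sin\alpha$. The identity is Wolfson's formula for minimal surfaces in a K\"ahler--Einstein surface~\cite{Wol89}.

\subsection{The curvature equations}
If $f$ is holomorphic, then $\II_f$ is complex bilinear and \eqref{eq:gauss} becomes $K=-4-2|\II_f|^2$. Let $X$ be a closed Riemann surface of genus $g$, with hyperbolic metric $\hyp$, Laplacian $\Delta$ and canonical bundle $K_X$. For an effective divisor $D$, let $\beta$ be the canonical section of $\mathcal O(D)$. We measure it with a metric of constant curvature, so that
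\[
\tfrac12\Delta\log|\beta|^2=-\frac{\deg D}{2g-2}\quad\text{on }X\setminus D\,.
\]
We use the fundamental theorem for holomorphic immersions in the following form.

\begin{proposition}\label{prop:fund}
Let $u$ be a smooth function on $X$, and let $\nu$ be the product of $|\beta|^2$ with a smooth positive function. Assume that
\begin{equation}\label{eq:system}
\left\{\begin{array}{rll}
\Delta u&=4e^{2u}+2\nu-1&\text{on }X\,,\\[2pt]
\frac12\Delta\log\nu&=-(1+2e^{2u}+4\nu)&\text{on }X\setminus D\,.
\end{array}\right.
\end{equation}
Then there is an equivariant holomorphic immersion $f:\widetilde X\to\HC$ with induced metric $e^{2u}\hyp$ and $|\II_f|^2=\nu e^{-2u}$.
\end{proposition}
\begin{proof}
Put $L=K_X^3(-D)$. By \cite[Theorem 2.1]{Bro24}, a smooth solution $(u',v')$ of
\[
\Delta u'=2e^{2u'}-1+e^{-4u'-2v'}|\beta|^2\,,\qquad\Delta v'=\frac{\deg L}{2g-2}-3e^{2u'}
\]
gives an equivariant holomorphic immersion with induced metric $e^{2u'}\hyp$, when the ambient holomorphic curvature is $-2$. Define $u'$ and $v'$ by $e^{2u'}=2e^{2u}$ and $2\nu=e^{-4u'-2v'}|\beta|^2$. The first equation is that of \eqref{eq:system}, and
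\[
\Delta v'=\tfrac12\Delta\log|\beta|^2-\tfrac12\Delta\log\nu-2\Delta u=3-\frac{\deg D}{2g-2}-6e^{2u}
\]
is the second. In our normalization the induced metric is $e^{2u}\hyp$. Its curvature is $-4-2\nu e^{-2u}$, which gives $|\II_f|^2$.
\end{proof}

\section{Almost-Fuchsian immersions}
The interest of the almost-Fuchsian condition lies in the following result.

\begin{theorem}[\cite{Bro26}, see also {\cite[Section 3]{Bro24}}]
Let $f$ be an immersion, equivariant under $\rho:\pi_1\Sigma_g\to\PU(2,1)$, with $\sup|\II_f|<1$. Then $f$ is an embedding and $\rho$ is convex-cocompact. If $f$ is minimal, its image is the only $\rho$-invariant minimal surface.
\end{theorem}

\begin{remark}
The quantity required to be less than $\frac12$ in the curvature equations of \cite[Section 3.1]{Bro24} is our $|\II_f|^2$. This stricter condition is met in Theorem~A when $d\leq g/10$, and in Theorem~B when $\eta\leq\frac12$.
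\end{remark}

\subsection{Constraints on the Toledo invariant}
\begin{proposition}\label{prop:lower}
If $f$ is a $\rho$-equivariant holomorphic immersion and $\Tol(\rho)=2-2g+\frac23d$, then the mean value of $|\II_f|^2$ is $\frac{2d}{3g-3-d}$.
\end{proposition}
\begin{proof}
The area is $A=\frac\pi2|\Tol(\rho)|=\frac\pi3(3g-3-d)$. The Gauss--Bonnet formula reads $4A+2\int|\II_f|^2=4\pi(g-1)$, so $\int|\II_f|^2=\frac{2\pi d}3$.
\end{proof}

\begin{proof}[Proof of Theorem C]
We first show that $\alpha$ never equals $\frac\pi4$. Suppose that it does at a point of the universal cover, and let $r$ be the distance to this point. Since $-4.1\leq K\leq-1$, the function $r^2$ is smooth and satisfies
\[
\Delta(r^2/2)\leq1+\sqrt{4.1}\,r\coth(\sqrt{4.1}\,r)\leq2+\tfrac{4.1}3r^2\,.
\]
Consider a point where $\alpha+r^2/2$ is minimal. The function $\alpha$ is $2\sqrt\eta$-Lipschitz, so at this point $r^2/2\leq\frac\pi4-\alpha\leq2\sqrt\eta\,r$. Hence $r\leq4\sqrt\eta$ and $\alpha\geq\frac\pi4-8\eta>0$, and $\alpha$ is smooth there. It follows that $r=|\nabla\alpha|\leq2\sqrt\eta$. Therefore $r^2\leq0.2$ and $\frac\pi4-0.2\leq\alpha\leq\frac\pi4$. By \eqref{eq:angle},
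\[
\Delta\alpha=\cot\alpha\,|\nabla\alpha|^2-3\sin2\alpha\leq0.2\cot(\tfrac\pi4-0.2)-3\cos(0.4)<-2.4\,,
\]
while $\Delta(r^2/2)<2.3$. This is impossible at a minimum. Reversing the orientation, we see that $\alpha$ also avoids $\frac{3\pi}4$.

By connectedness, two cases remain. If $\frac\pi4<\alpha<\frac{3\pi}4$ everywhere, we apply \eqref{eq:angle} at the extrema of $\alpha$ and get $\alpha\equiv\frac\pi2$. Otherwise $\cos\alpha$ has constant sign and $|\cos\alpha|>1/\sqrt2$. Then $1+3\cos^2\alpha\leq4|\cos\alpha|$, so $-K\leq(4+2\sqrt2\,\eta)|\cos\alpha|$. Integrating gives $2g-2\leq(1+\eta/\sqrt2)\,|\Tol(\rho)|$, which implies the claim.
\end{proof}

\section{Balanced sections on cyclic covers of the sphere}\label{sec:balanced}
Let $g\geq6$ and $n=2g+1$. Tile the hyperbolic disc by equilateral triangles with angles $\pi/n$. Let $\Lambda$ be the orientation-preserving subgroup of the group generated by the reflections in their sides. Send the three standard generators of $\Lambda$ to $1,1,-2\in\Z/n$. As $n$ is odd, the kernel is torsion-free. It uniformizes a closed surface $X$ of Euler characteristic $3-n$, hence of genus $g$. The group $\Z/n$ acts on $X$ with three fixed points $p_1,p_2,p_3$, the images of the vertices.

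Fix a divisor $D=k_1p_1+k_2p_2+k_3p_3$ with all $k_i\geq g-1$. The function $|\beta|^2$ is $\Z/n$-invariant, since its logarithm is determined by $D$ up to a constant.

\begin{proposition}\label{prop:balanced}
Let $\nu=|\beta|^2e^{2v}$, where $v\in C^2(X)$ is $\Z/n$-invariant. If $\frac12\Delta\log\nu\geq-\frac{13}6$ on $X\setminus D$, then
\[
\int_X\nu>\frac{\pi n}3\max\nu\,.
\]
\end{proposition}
\begin{proof}
Put $\kappa=\frac{13}6$ and lift $\nu$ to the unit disc. Place any given point at the origin, let $k\geq0$ be the multiplicity of $D$ there, and write $t=|z|^2$. Since $\Delta\log(1-t)=-1$, the continuous function
\[
F=\frac{\nu}{t^k(1-t)^{2\kappa}}
\]
has a subharmonic logarithm. So it is subharmonic. Let $x$ be a point of the disc where $\nu$ is maximal.

\emph{Step 1: $x$ is far from the vertices.} Place a vertex at the origin. The function $t^k(1-t)^{2\kappa}$ is strictly increasing up to $t=k/(k+2\kappa)$. The maximum principle for $F$ therefore gives $\nu<\max\nu$ on $\{t<k/(k+2\kappa)\}$. The hyperbolic radius $R$ of this disc satisfies
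\[
\sinh R=\frac{\sqrt{k(k+2\kappa)}}\kappa\geq\frac{\sqrt{(g-1)(g+10/3)}}\kappa\geq\frac{n}{2\kappa}=\frac{3n}{13}\,.
\]

\emph{Step 2: every $\gamma\neq1$ in $\Lambda$ satisfies $\sinh\frac12d(x,\gamma x)>0.71$.} If $\gamma$ fixes a vertex, it rotates by a nonzero multiple of $2\pi/n$. By Step 1 and $n\geq13$,
\[
\sinh\tfrac12d(x,\gamma x)\geq\frac{3n}{13}\sin\frac\pi n\geq3\sin\frac\pi{13}>0.71\,.
\]
Suppose that $\gamma$ fixes no vertex, and let $T$ be a tile containing $x$. The three vertices of $T$ lie in different $\Lambda$-orbits, so $T$ and $\gamma T$ have no common vertex. A generic geodesic segment from $T$ to $\gamma T$ crosses a sequence of edges. Two consecutive edges share a vertex, but no vertex is shared by all of them. Hence the segment crosses two opposite sides of a rhombus made of two tiles. These sides are exchanged by the half-turn about the centre of the rhombus. Their distance is thus at least $2\delta$, where $\delta$ is the distance from the centre to the line carrying a side. The side length $a$ of a tile satisfies $\cosh\frac a2=\cos\frac\pi{2n}/\sin\frac\pi n$, so
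\[
\sinh^2\delta=\sinh^2\frac a2\,\sin^2\frac\pi n=\cos^2\frac\pi{2n}-\sin^2\frac\pi n>0.9\,.
\]
As $d(x,\gamma x)\geq d(T,\gamma T)\geq2\delta$, the claim follows.

\emph{Step 3: the mean value inequality.} Place $x$ at the origin, so that $k=0$. The disc $\{t<\frac1{10}\}$ has radius $r$ with $\sinh r=\frac{2\sqrt{10}}9<0.71$. By Step 2, it gives $n$ disjoint embedded discs in $X$. The mean of $\nu$ on a circle about $x$ is at least $\nu(x)(1-t)^{2\kappa}$, and the area element is $4\pi(1-t)^{-2}dt$. Hence
\[
\int_X\nu\geq4\pi n\,\nu(x)\int_0^{1/10}(1-t)^{7/3}dt\geq4\pi n\,\nu(x)\Big(\frac1{10}-\frac7{600}\Big)>\frac{\pi n}3\nu(x)\,.\qedhere
\]
\end{proof}

\section{Existence of holomorphic almost-Fuchsian immersions}
\begin{proof}[Proof of Theorem A]
Since $1\leq d\leq g/6$, we have $g\geq6$. Take $X$ as in Section~\ref{sec:balanced} and
\[
D=(g-1)p_1+(g-1)p_2+(g-1+d)p_3\,.
\]
Consider the closed convex set
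\[
\mathcal C=\Big\{\nu\in C^{0,1/2}(X):\ \nu\text{ is }\Z/n\text{-invariant},\ 0\leq\nu\leq\frac dg,\ \int_X\nu=\frac{2\pi d}3\Big\}\,.
\]
It contains the constant $\frac d{6(g-1)}$. We define a map $\Psi:\mathcal C\to\mathcal C$ whose fixed points solve \eqref{eq:system}.

Let $\nu\in\mathcal C$. Constant sub- and supersolutions give a solution of $\Delta u=4e^{2u}+2\nu-1$ with
\begin{equation}\label{eq:ubound}
\frac14\Big(1-\frac{2d}g\Big)\leq e^{2u}\leq\frac14\,.
\end{equation}
By the maximum principle, $u$ is unique, hence invariant, and depends continuously on $\nu$ for the uniform norms. Integrating the equation gives
\begin{equation}\label{eq:area}
\int_Xe^{2u}=\pi(g-1)-\frac{\pi d}3\,.
\end{equation}
Put $q=1+2e^{2u}+4\nu$. Then
\[
0<q\leq1+\frac12+\frac46=\frac{13}6\quad\text{and}\quad\int_Xq=2\pi(3g-3+d)=2\pi\deg D\,.
\]
The equation $\Delta v=\frac{\deg D}{2g-2}-q$ is therefore solvable. Its solutions are invariant and differ by constants. Choose the one for which $\Psi(\nu)=|\beta|^2e^{2v}$ has integral $\frac{2\pi d}3$. On $X\setminus D$ we have $\frac12\Delta\log\Psi(\nu)=-q$, so Proposition~\ref{prop:balanced} gives
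\[
\max\Psi(\nu)<\frac{2d}n<\frac dg\,.
\]
Thus $\Psi(\nu)\in\mathcal C$.

By the $L^p$ estimates for $\Delta$, the function $v$ is bounded in $C^1(X)$, and depends continuously in this norm on $q\in C^0(X)$. So $\Psi$ is continuous with relatively compact image. Schauder's theorem provides a fixed point $\nu$. The pair $(u,\nu)$ solves \eqref{eq:system}, and it is smooth by elliptic regularity. By \eqref{eq:ubound}, the immersion of Proposition~\ref{prop:fund} satisfies
\[
|\II_f|^2=\nu e^{-2u}<\frac{4d}{g-2d}\leq1\,.
\]
Finally, \eqref{eq:area} gives $\Tol(\rho)=-\frac2\pi\int_Xe^{2u}=2-2g+\frac23d$.
\end{proof}

\section{A minimal surface between a complex line and a Lagrangian plane}\label{sec:wall}
We use the Siegel model
\[
\HC=\{(\zeta,\xi)\in\C^2:\ \varrho=\operatorname{Re}\xi-|\zeta|^2>0\}\,.
\]
Put $\varpi=\partial\log\varrho=(\frac12d\xi-\bar\zeta\,d\zeta)/\varrho$. The metric is $|d\zeta|^2/\varrho+|\varpi|^2$. Its Levi-Civita connection is obtained from the flat connection $\nabla^0$ of $\C^2$ by
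\begin{equation}\label{eq:LC}
\nabla_VV'=\nabla^0_VV'-\varpi(V)V'-\varpi(V')V\,.
\end{equation}
The isometries $n_x(\zeta,\xi)=(\zeta+x,\xi+2x\zeta+x^2)$, $x\in\R$, preserve the Lagrangian plane
\[
\mathcal R=\{(x,x^2+y^2):\ x\in\R,\ y>0\}\,,
\]
whose metric is $(dx^2+dy^2)/y^2$. For $x\in\R$ and $y>1$, define
\[
w(x,y)=n_x\Big(-\frac iy,\,y^2\Big)=\Big(x-\frac iy,\ x^2-\frac{2ix}y+y^2\Big)\,.
\]

\begin{proposition}\label{prop:wall}
The map $w$ is a minimal immersion, and
\[
|\II_w|^2=\frac{9(y^4-1)^3}{y^4(y^4+3)^3}\leq\eta_*\,.
\]
\end{proposition}
\begin{proof}
By invariance we compute at $x=0$, where $\varrho=y^2-y^{-2}$. Write a tangent vector $(a,b)$ as $[a,c]$ with $c=\frac b2-\bar\zeta a$. Its squared norm is $|a|^2/\varrho+|c|^2/\varrho^2$. We have
\[
w_x=[1,\,-2i/y]\,,\qquad w_y=[i/y^2,\,y+y^{-3}]\,,
\]
and \eqref{eq:LC} gives
\begin{align*}
\nabla_xw_x=-\nabla_yw_y&=\varrho^{-1}\,[\,4i/y,\ y^2+7y^{-2}\,]\,,\\
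\nabla_xw_y&=\varrho^{-1}\,[\,-y-3y^{-3},\ i(5+3y^{-4})\,]\,.
\end{align*}
The real planes $E=[\R,i\R]$ and $E'=[i\R,\R]$ are orthogonal. The first contains $w_x$ and $\nabla_xw_y$, and the second contains $w_y$ and $\nabla_xw_x$. Both $w_x$ and $w_y$ have squared norm $\lambda^2=(y^2+3y^{-2})/\varrho^2$. So $w$ is conformal and harmonic, hence minimal.

In the real coordinates of $E$ and $E'$, the pairs $(w_x,\nabla_xw_y)$ and $(w_y,\nabla_xw_x)$ have determinants $3y^{-2}$ and $-3y^{-2}$. The area element of each plane is $\varrho^{-3/2}$ times the determinant. Hence $\II_w(\partial_x,\partial_x)$ and $\II_w(\partial_x,\partial_y)$ are orthogonal, and both have length $3y^{-2}\varrho^{-3/2}\lambda^{-1}$. It follows that $|\II_w|=3y^{-2}\varrho^{-3/2}\lambda^{-3}$, which is the stated formula. The maximum is reached at $y^4=5+2\sqrt7$, and equals $\eta_*$.
\end{proof}

Both ends of $w$ are asymptotically totally geodesic. For $y\to1$, use the isometries
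\[
A_\delta(\zeta,\xi)=\Big(\frac{\zeta+i}{\sqrt\delta},\ \frac{\xi-2i\zeta+1}\delta\Big)\,.
\]
As $\delta\to0$, smoothly on compact subsets of $\{Y>0\}$,
\begin{equation}\label{eq:complexend}
A_\delta\,w(\delta X,1+\delta Y)\longrightarrow\big(0,-4i(X+iY)\big)\,.
\end{equation}
The limit is a holomorphic parametrization of the complex line $\mathcal L=\{\zeta=0\}$. Moreover
\begin{equation}\label{eq:vertical}
A_\delta n_\delta A_\delta^{-1}(\zeta,\xi)=\big(\zeta+\sqrt\delta,\ \xi+2\sqrt\delta\,\zeta-4i+\delta\big)
\end{equation}
converges to the isometry $P(\zeta,\xi)=(\zeta,\xi-4i)$, which acts on $\mathcal L$ by $X\mapsto X+1$.

For $y\to\infty$, the isometry $(\zeta,\xi)\mapsto(\zeta/R,\xi/R^2)$ takes $w(RX,RY)$ to
\begin{equation}\label{eq:realend}
\Big(X-\frac i{R^2Y},\ X^2-\frac{2iX}{R^2Y}+Y^2\Big)\,,
\end{equation}
which converges to the parametrization of $\mathcal R$ as $R\to\infty$. In particular, every covariant derivative of $\II_w$ is bounded.

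\section{Existence of almost-Fuchsian representations in every component}
We build equivariant immersions that are almost minimal, and then correct them.

\subsection{Correcting the mean curvature}
\begin{lemma}\label{lem:perturb}
Let $0<s<s'<1$ and $B>0$. There is $\eps>0$, independent of the genus, with the following property. If $\rho:\pi_1\Sigma_g\to\PU(2,1)$ has an equivariant immersion $f$ satisfying everywhere
\begin{equation}\label{eq:admissible}
|\II_f|<s\,,\qquad|\nabla^j\II_f|<B\quad(1\leq j\leq3)\,,\qquad|H|+|\nabla H|<\eps\,,
\end{equation}
then $\rho$ has an equivariant minimal immersion with $\sup|\II|<s'$.
\end{lemma}
\begin{proof}
The induced metric has curvature in $[-6,0)$. So the universal cover has infinite injectivity radius, and \eqref{eq:admissible} bounds its geometry and that of the normal bundle. We compute H\"older norms on its unit balls. All the constants below then depend only on $s$ and $B$.

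Let $V$ be a small equivariant normal field. Take the mean curvature of $\exp_fV$, transport it back to $f$ along the normal geodesics, and project it to the normal bundle of $f$. Call the result $\mathcal H(V)$. For $V$ small in $C^1$, it vanishes only if $\exp_fV$ is minimal. The operator $\mathcal H$ is quasilinear of order two, and $\mathcal H(V)=H+\mathcal JV+Q(V)$, where $\mathcal J$ is the Jacobi operator, $Q(0)=0$, and
\[
\|Q(V)-Q(V')\|_{C^{0,1/2}}\leq C\big(\|V\|_{C^{2,1/2}}+\|V'\|_{C^{2,1/2}}\big)\|V-V'\|_{C^{2,1/2}}
\]
on a ball of fixed radius. We have $\mathcal J=\Delta^\perp+\mathcal S$, where $\mathcal S$ is symmetric and
\[
\langle\mathcal SV,V\rangle=\sum_i\mathrm{sec}(e_i,V)|V|^2+\sum_{i,j}\langle\II_f(e_i,e_j),V\rangle^2\leq-2(1-s^2)|V|^2\,.
\]
Thus $\mathcal J$ is self-adjoint and negative definite on the closed surface, hence invertible. Evaluating at a maximum of $|V|$ gives $2(1-s^2)\sup|V|\leq\sup|\mathcal JV|$. The local Schauder estimates then give $\|V\|_{C^{2,1/2}}\leq C\|\mathcal JV\|_{C^{0,1/2}}$.

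For $\eps$ small, $V\mapsto-\mathcal J^{-1}(H+Q(V))$ is therefore a contraction of a ball of radius $O(\eps)$ in $C^{2,1/2}$. Its fixed point gives a minimal immersion with $|\II|\leq s+O(\eps)$.
\end{proof}

Fix $\eta\in(\eta_*,1)$. Choose $s,s'$ with $\eta_*<s^2<s'^2=\eta$, and $B$ larger than $\sup|\nabla^j\II_w|$ for $j\leq3$. Let $\eps$ be given by Lemma~\ref{lem:perturb}. We call an immersion \emph{admissible} if it satisfies \eqref{eq:admissible}. This is a pointwise condition, which on a compact set is open in the $C^\infty$ topology. Totally geodesic surfaces and $w$ are admissible.

\subsection{Pieces and gluing}
We regard an equivariant map as a section of a flat $\HC$-bundle. Such sections can be glued along collars on which they are isomorphic.

\begin{definition}
A \emph{piece} is a compact connected oriented surface $S$ with an admissible equivariant immersion of $\widetilde S$, such that each boundary component is of one of two types.
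\begin{enumerate}
\item \emph{Complex.} A lifted collar is mapped, preserving orientation, to a one-sided neighbourhood of a geodesic in a complex line. The holonomy translates along the geodesic by a length $\ell>0$, and may rotate about the complex line. We denote by $\psi\in\R/2\pi\Z$ the holonomy angle of the normal connection along the oriented boundary.
\item \emph{Real.} A lifted collar is mapped to a one-sided neighbourhood of a geodesic in a Lagrangian plane. The holonomy is the transvection of length $\ell>0$ along the geodesic. We put $\psi=0$.
\end{enumerate}
\end{definition}

The group $\PU(2,1)$ acts transitively on unitary frames. So two complex boundary components with data $(\ell,\psi)$ and $(\ell,-\psi)$ can be glued, and so can two real components of the same length. The result is again a piece. Set
\[
m(S)=\frac3\pi\int_Sf^*\omega\,.
\]
This number is additive under gluing, and $\Tol=-\frac23m$ on a closed piece. The line bundle $\Lambda^2_\C f^*T\HC$ descends to $S$. It has curvature $-6f^*\omega$ and boundary holonomies $e^{i\psi_j}$. Hence
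\begin{equation}\label{eq:congruence}
\sum_j\psi_j\equiv-2\pi\,m(S)\pmod{2\pi}\,.
\end{equation}

\begin{lemma}\label{lem:closing}
Let $S_1,\dots,S_k$ be pieces with $b\geq3$ complex boundary components in total, and let $h\geq0$. Suppose that
\[
\tfrac32(2h-2+b)+\sum_im(S_i)\in\Z\,.
\]
Then there is a piece $C$ of genus $h$ with $b$ boundary components and $m(C)=\frac32(2h-2+b)$, which can be glued to all the complex boundary components of the $S_i$.
\end{lemma}
\begin{proof}
Give $C$ a metric of curvature $-4$ with geodesic boundary of the required lengths, and develop it into $\mathcal L$. Its area gives the value of $m(C)$. Since $\pi_1C$ is free, the holonomy lifts to the stabilizer of $\mathcal L$. We may multiply it by any homomorphism to the group $\mathrm U(1)$ of rotations about $\mathcal L$. This changes the boundary angles arbitrarily, subject to keeping their sum. By \eqref{eq:congruence} and the hypothesis, this sum is the required one.
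\end{proof}

We will also use the standard fact that equivariant maps follow deformations of the holonomy. Let $f_0$ be $\rho_0$-equivariant on a compact surface, and let $\rho$ be close to $\rho_0$. On some boundary collars, prescribe maps that are close to $f_0$ and equivariant for the boundary holonomies of $\rho$. Then there is a $\rho$-equivariant map, $C^\infty$-close to $f_0$ on a fundamental domain, which equals the prescribed maps near the boundary and depends continuously on the data. Indeed, over a finite cover by discs, the local expressions of $f_0$ are local sections of the new flat bundle which almost agree on overlaps. One patches them, together with the prescribed maps, by geodesic interpolation with cut-off functions.

The axis of a loxodromic element and the complex line containing it vary continuously with the element. Prescribing collars in Fermi coordinates, we can therefore keep complex boundary components complex during a small deformation.

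\begin{lemma}\label{lem:torus}
There is a continuous family $(T_t)_{t\in[0,1]}$ of pieces, each a one-holed torus with complex boundary, such that $m(T_t)$ is not constant.
\end{lemma}
\begin{proof}
Start with a one-holed torus with geodesic boundary in $\mathcal L$, whose holonomy is generated by $a_0,b_0\in\SU(1,1)\subset\SU(2,1)$. Any path $(a_t,b_t)$ in a small neighbourhood of $(a_0,b_0)$ in $\SU(2,1)^2$ gives a continuous family of pieces.

The function $\Tr[a,b]-\Tr([a,b]^{-1})$ is holomorphic on $\mathrm{SL}(3,\C)^2$. It is not identically zero, because $e^{2\pi i/3}\mathrm{Id}$ is the commutator of a diagonal matrix and a cyclic permutation matrix. So it does not vanish on any open subset of the real form $\SU(2,1)^2$, where it equals $2i\operatorname{Im}\Tr[a,b]$. We may thus choose a path from $(a_0,b_0)$ such that $\Tr[a_1,b_1]\notin\R$.

The loxodromic element $[a_t,b_t]$ has eigenvalues $\lambda_t^{\pm1}e^{i\phi_t}$ and $e^{-2i\phi_t}$, with $\lambda_t>1$ and $\phi_t$ continuous. Its boundary angle is $\psi_t=\pm3\phi_t$. As $\phi_0\in\pi\Z$ and $\phi_1\notin\pi\Z$, the angle $\psi_t$ is not constant. By \eqref{eq:congruence}, neither is $m(T_t)$.
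\end{proof}

\begin{lemma}\label{lem:transition}
There is a piece $W$ which is a pair of pants with two complex boundary components and one real boundary component.
\end{lemma}
\begin{proof}
Take a pair of pants of curvature $-4$ with two geodesic boundary components and one cusp. Its fundamental group is free on the cusp loop $\gamma$ and another loop $\gamma'$. Develop it into $\mathcal L$, with a holonomy $\rho_0$ such that $\rho_0(\gamma)=P$. In the coordinates of \eqref{eq:complexend}, a neighbourhood of the cusp is $\{Y\geq Y_0\}$ modulo $X\mapsto X+1$. Cut it at $Y=Y_0+1$ to get a compact surface $S_0$. We will replace the cusp by an annulus taken from $w$. We choose three parameters $R$, $\delta$ and $M$, in this order.

\emph{Flattening the Lagrangian end.} Let $\chi$ be a smooth function equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. Put
\[
c(y)=\Big(-\frac{i\,\chi(y/R)}y,\ y^2\Big)\,.
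\]
The map $n_xc(y)$ equals $w$ for $y\leq R$, and parametrizes part of $\mathcal R$ for $y\geq2R$. On $R\leq y\leq2R$, rescale it as in \eqref{eq:realend}. It then differs from the parametrization of $\mathcal R$ by $O(R^{-2})$ in every $C^k$ norm, locally in $X$. Fix $R$ so large that $n_xc(y)$ is admissible.

\emph{Attaching the complex end.} Define $\rho(\gamma)=A_\delta n_\delta A_\delta^{-1}$ and $\rho(\gamma')=\rho_0(\gamma')$. On the collar $Y_0\leq Y\leq Y_0+1$, prescribe the $\rho(\gamma)$-equivariant map
\begin{equation}\label{eq:collar}
A_\delta\,n_{\delta X}\,c(1+\delta Y)\,.
\end{equation}
By \eqref{eq:complexend} and \eqref{eq:vertical}, these data converge to the initial ones as $\delta\to0$. Fix $\delta$ so small that $1+\delta(Y_0+1)<R$, and that these data and all nearby ones extend to admissible immersions of $\widetilde S_0$ for which the other two boundary components are complex.

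\emph{Opening the cusp.} The group $\SO_0(2,1)$ acts on $\mathcal R$, the upper half-plane with coordinate $z=x+iy$. The subgroup $(n_x)$ is the flow of $\partial_z$. For $M>2R$, let $(n^M_x)\subset\SO_0(2,1)$ be the flow of $(1-z^2/M^2)\partial_z$. It consists of transvections along the geodesic $|z|=M$, and its generator converges to that of $(n_x)$ as $M\to\infty$. Consider
\[
n^M_x\,c(y)\,,\qquad1+\delta Y_0\leq y\leq M\,.
\]
The geometry of this map does not depend on $x$. On the fixed compact range $y\leq2R$, it is admissible for $M$ large. On $2R\leq y\leq M$, it parametrizes a strip in $\mathcal R$ bounded by the axis $|z|=M$.

Now replace $n$ by $n^M$ in the definition of $\rho(\gamma)$ and in \eqref{eq:collar}. For $M$ large, we still get an admissible immersion of $\widetilde S_0$. The formula \eqref{eq:collar} continues it up to $1+\delta Y=M$. This adds to $S_0$ an admissible annulus ending in a real boundary component.
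\end{proof}

\subsection{Assembling the pieces}
\begin{proof}[Proof of Theorem B]
By Lemma~\ref{lem:torus}, we can fix $N\geq1$ such that the range of $t\mapsto N\,m(T_t)$ is an interval of length at least $6$. Let $h\geq N+1$. The piece $W$ and $N$ copies of $T_t$ have $N+2$ complex boundary components. We want to glue them to a piece $C$ of genus $h-N-1$, as in Lemma~\ref{lem:closing}. The result would have genus $h$, one real boundary component, and
\[
m=3h+\mu(t)\,,\qquad\mu(t)=m(W)+N\,m(T_t)-\tfrac32(N+2)\,.
\]
Lemma~\ref{lem:closing} allows this whenever $\mu(t)$ is an integer. The function $\mu$ does not depend on $h$, and it takes six consecutive integer values $a,\dots,a+5$. For every $h\geq N+1$ and $0\leq j\leq5$, we thus have a piece $S_{h,j}$ of genus $h$ with
\[
m(S_{h,j})=3h+a+j\,.
\]
Its boundary is the real boundary component of $W$.

Composing with an antiholomorphic isometry gives a piece $\overline S_{h,j}$ with the opposite value of $m$, and with a real boundary of the same length. For $N+1\leq h\leq g-N-1$, glue $S_{h,j}$ to $\overline S_{g-h,0}$. We obtain a closed piece of genus $g$ with
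\[
m=3(2h-g)+j\,.
\]
As $h$ and $j$ vary, this takes every integer value with $|m|\leq3g-6N-6$. By Lemma~\ref{lem:perturb}, each of these representations has an equivariant minimal immersion with $\sup|\II|^2<\eta$.

The remaining values are $|m|=3g-3-d$ with $0\leq d<6N+3$. Up to complex conjugation, we may assume $m>0$. For $d=0$, take a representation acting cocompactly on $\mathcal L$. For $d\geq1$, Theorem~A applies as soon as $g\geq6(6N+3)/\eta$, and gives $\sup|\II|^2<6d/g<\eta$. Since $\Tol=-\frac23m$, all Toledo invariants are obtained.
\end{proof}

\appendix
\section{Convex-cocompact representations in every genus}
We prove Theorem~D, following the method of Filip~\cite{Fil21}.

\begin{proof}[Proof of Theorem D]
For $p=3g-3$, take a representation acting cocompactly on a complex line. The quotient is the normal disc bundle, of degree $1-g$.

Suppose $p<3g-3$. Let $X$ be any Riemann surface of genus $g$ and $D$ an effective divisor of degree $p$. Consider the Higgs bundle
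\[
E=L_1\oplus L_0\oplus L_{-1}=K_X(-D)\oplus\mathcal O\oplus K_X^{-1}\,.
\]
Its Higgs field $\Phi$ is the sum of the inclusion $L_1\to L_0\otimes K_X$ and the identity $L_0\to L_{-1}\otimes K_X$. The only proper nonzero invariant subbundles are $L_{-1}$ and $L_0\oplus L_{-1}$. Their slopes $2-2g$ and $1-g$ are less than the slope $-p/3$ of $E$, so $(E,\Phi)$ is stable.

By Simpson's theorem~\cite{Sim88}, there is a Hermitian metric on $E$, making the $L_i$ orthogonal, whose Chern connection $\nabla$ is such that $\nabla+\Phi+\Phi^*$ is projectively flat. This connection preserves the form $|\sigma_1|^2-|\sigma_0|^2+|\sigma_{-1}|^2$. Let $\rho:\pi_1X\to\PU(2,1)$ be its holonomy. The negative line $L_0$ defines an equivariant map $f:\widetilde X\to\HC$. The bundle $f^*T\HC=\Hom(L_0,L_1\oplus L_{-1})$ has degree $-p$. Its degree is also $-\frac3\pi\int f^*\omega$, so $\Tol(\rho)=-\frac23p$.

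Give $X$ the metric for which $\Phi:TX\to\Hom(L_0,L_{-1})$ is an isometry. On $\widetilde X$, twist $E$ by a Hermitian line bundle to make the connection flat. A point $o\in\HC$ is then represented by a parallel section $\sigma=(\sigma_1,\sigma_0,\sigma_{-1})$ with
\[
|\sigma_0|^2=1+|\sigma_1|^2+|\sigma_{-1}|^2\,,\qquad|\sigma_0(x)|=\cosh d(f(x),o)\,.
\]
Since $\sigma$ is parallel, $\nabla\sigma_{-1}=-\Phi\sigma_0$. At each point, $\nabla\sigma_{-1}$ is thus a similarity of ratio $|\sigma_0|\geq1$. It follows that the zeros of $\sigma_{-1}$ are nondegenerate. Away from them, the function $G=\operatorname{arsinh}|\sigma_{-1}|$ satisfies
\[
|\nabla G|=\frac{|\sigma_0|}{\sqrt{1+|\sigma_{-1}|^2}}\geq1\,.
\]
By completeness, the descending gradient line of $|\sigma_{-1}|^2$ starting at $x$ converges to a zero of $\sigma_{-1}$, and has length at most $G(x)$. The zeros are nondegenerate minima, so their basins of attraction are open. They are disjoint and cover the connected surface $\widetilde X$. Hence there is exactly one zero $x_o$, and
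\[
d(x,x_o)\leq G(x)\leq d(f(x),o)\,.
\]
For $o=f(x')$ the zero is $x'$. So $d(x,x')\leq d(f(x),f(x'))$ for all $x,x'$. The map $f$ is also Lipschitz, so it is a quasi-isometric embedding, and $\rho$ is convex-cocompact.

Finally, $o\mapsto x_o$ is equivariant, and it is smooth by the implicit function theorem. Its fibre over $x$ is the set of negative lines in $(L_0\oplus L_1)_x$, that is, the unit disc of $\Hom(L_0,L_1)_x$. This identifies $\rho\backslash\HC$ with the unit disc bundle of $K_X(-D)$, which has degree $2g-2-p$. The components with positive Toledo invariant are obtained by complex conjugation.
\end{proof}

\end{document}
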